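# A short proof that few relators suffice for an unsolvable word problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kegel, Li and Ren constructed a group with 3 generators, 9 relators and unsolvable word problem. We give a one-page proof of their theorem, with 2 generators and 8 relators. We start from any finitely presented group with unsolvable word problem, place its relators in commuting conjugates of one subgroup, and impose only their product. A separate refinement shows that every finitely presented group embeds in a group with 2 generators and 3 relators.

## 1. Introduction

### Previous results

Novikov [Nov] and Boone [Boo] proved that some finitely presented group has unsolvable word problem. Collins [Col] found an example with 14 relators. Borisov [Bor] found one with 12, using Matiyasevich's undecidable three-relation semigroup (see [Mat]). To my knowledge, the best previous result is due to Kegel, Li and Ren [KLR, Theorem 1.1]:

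> There is a 3-generator, 9-relator group with unsolvable word problem.

Their proof uses Matiyasevich's semigroup, Borisov's theorem, and two assertions from inside Borisov's proof. It adds two HNN extensions to Borisov's tower. Its main work is to determine presentations of the four associated subgroups by repeated use of Britton's lemma.

### What is new

The main contribution is a short proof of the following theorem.

**Theorem 1.** *There is a 2-generator, 8-relator group with unsolvable word problem.*

Adding a generator, and a relator that kills it, gives exactly the theorem of [KLR]. The whole proof is in Section 2. It uses no semigroups, no previously known small example, and no analysis of subgroups of an HNN tower. Section 3 deduces the other two theorems of [KLR] and their corollary on 4-manifolds.

Section 4, which is not needed for any of this, takes the method further.

**Theorem 2.** *Every finitely presented group embeds in a 2-generator, 3-relator group. In particular, some 2-generator, 3-relator group has unsolvable word problem.*

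Earlier embedding theorems of this kind used 26 relators (Boone and Collins [BC]) and 21 relators (Valiev [Val]).

### What is assumed

Write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$. Permutations act on the right. Theorem 1 uses two classical facts.

**Fact A** ([Nov], [Boo]). *Some finitely presented group has unsolvable word problem.*

**Fact B** (Higman, Neumann and Neumann [HNN]). *A group with a finite $m$-relator presentation embeds in a 2-generator, $m$-relator group.*

Here is the standard proof of Fact B, to confirm the count. Let the group $K$ have generators $x_1,\dots,x_k$. In $K*F(u,v)$, each of the families
$$(u,\ u^{v},\dots,u^{v^k})\qquad\text{and}\qquad (v,\ x_1v^{u},\dots,x_kv^{u^k})$$
freely generates a free subgroup, as one sees by projecting to $F(u,v)$. So $K$ embeds in the HNN extension with relations $u^y=v$ and $(u^{v^i})^y=x_iv^{u^i}$ for $1\le i\le k$. Use these relations to eliminate $v,x_1,\dots,x_k$. Two generators $u,y$ and $m$ relators remain.

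Fact A gives no bound on the number of relators, and Fact B does not lower that number. The entire reduction takes place in Section 2.

### Sources of the ideas

Packing many relations into one long relation is Matiyasevich's idea for semigroups [Mat], although his unpacking mechanism is different. Deriving many pairwise relations from a few by a doubly transitive action is a known device. See Cornulier [Cor] for wreath products, and Guralnick, Kantor, Kassabov and Lubotzky [GKKL, §3.1], who use affine groups to present alternating groups. We combine this device with the observation that it suffices to make the original relators *central*, and that one relation does this for all of them.

## 2. Proof of Theorem 1

Let $K$ be a finitely presented group with unsolvable word problem, and let $\langle z\rangle$ be infinite cyclic. By Fact B, the free product $K*\langle z\rangle$ embeds in a group
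$$G=\langle a,b\mid r_1,\dots,r_n\rangle .$$
Choose an odd prime $p>n$ and a primitive root $g$ modulo $p$. Let $\Gamma$ be the group with generators $a,b,s,t$ and the following eight relations:

$$t^p=1,\qquad t^s=t^g, \tag{1}$$

$$[a,s]=1,\qquad [b,s]=1, \tag{2}$$

$$[a,a^t]=1,\qquad [a,b^t]=1,\qquad [b,b^t]=1, \tag{3}$$

$$r_1^{\,t}\;r_2^{\,t^2}\cdots r_n^{\,t^n}=1. \tag{4}$$

Let $H$ be the subgroup of $\Gamma$ generated by $a$ and $b$.

**Claim 1.** *A word in $a,b$ that is trivial in $G$ is central in $H$.*

*Proof.* Let $[x,y^t]=1$ be one of the relations (3). Conjugation by $s^k$, for $k\ge0$, fixes $x$ and $y$ and sends $t$ to $t^{g^k}$. The powers of $g$ cover all nonzero residues modulo $p$, so $x$ commutes with $y^{t^j}$ whenever $j\not\equiv0 \pmod p$. Conjugating by powers of $t$, we see that $x^{t^i}$ commutes with $y^{t^j}$ whenever $i\not\equiv j\pmod p$. Interchanging $i$ and $j$ covers the remaining pair $(x,y)=(b,a)$. Hence any two of the subgroups
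$$H^{t},\ H^{t^2},\ \dots,\ H^{t^n}$$
commute elementwise.

Relation (4) expresses $r_i^{\,t^i}$ as a product of elements of the subgroups $H^{t^j}$ with $j\ne i$. So $r_i^{\,t^i}$ commutes with $H^{t^i}$, which means that $r_i$ is central in $H$. Finally, a word that is trivial in $G$ is freely equal to a product of conjugates of the $r_i^{\pm1}$ by words in $a,b$. It is therefore central in $H$ too. ∎

**Claim 2.** *A word in $a,b$ that is trivial in $\Gamma$ is trivial in $G$.*

*Proof.* We make $\Gamma$ act on the set $G\times\mathbb Z/p$, viewed as $p$ sheets $G\times\{i\}$. Put
$$(x,i)\,t=(x,i+1),\qquad (x,i)\,s=(x,gi).$$
Let $a$ and $b$ act by right multiplication on sheet $0$ and fix all other points.

Relations (1) are immediate. Relations (2) hold because $s$ fixes sheet $0$ pointwise. Relations (3) hold because $a,b$ move only points of sheet $0$, while $a^t,b^t$ move only points of sheet $1$. Relation (4) holds because every $r_i$ acts trivially. So this is an action of $\Gamma$. A word $w$ in $a,b$ sends $(1,0)$ to $(w,0)$, which proves the claim. ∎

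Now fix words in $a,b$ that represent $z$ and the generators of $K$ in $G$. Substituting them turns any word $w$ in the generators of $K$ into a word in $a,b$. We have
$$w=1\ \text{ in }K\quad\Longleftrightarrow\quad [w,z]=1\ \text{ in }\Gamma .$$
The forward implication follows from Claim 1. Conversely, if $[w,z]=1$ in $\Gamma$, then Claim 2 gives $[w,z]=1$ in $K*\langle z\rangle\le G$, and this forces $w=1$.

Thus the 8-relator group $\Gamma$ has unsolvable word problem. By Fact B it embeds in a 2-generator, 8-relator group, whose word problem is then also unsolvable. This proves Theorem 1. ∎

## 3. Adian–Rabin families and 4-manifolds

An *Adian–Rabin family* is a recursively enumerable family of finite presentations for which no algorithm decides whether a given member presents the trivial group. Say that it has *type $(k,r)$* if every member has $k$ generators and $r$ relators. The other two theorems of [KLR] give families of types $(4,11)$ and $(2,10)$.

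We use two earlier reductions, both of which are also used in [KLR].

**Fact C** (Gordon [Gor, Lemma 2.1 and its proof]). *Suppose that a group with unsolvable word problem has a finite $m$-relator presentation in which some generator is trivial in the abelianization. Then there is an Adian–Rabin family of type $(2,m+1)$.*

**Fact D** (Markov's construction, refined by Gordon [Gor, §3] and Tancer [Tan]; see [KLR, §1.2]). *If there is an Adian–Rabin family of type $(k,r)$, then $\#_{r-k}(S^2\times S^2)$ is topologically unrecognizable and $\#_{r-1}(S^2\times S^2)$ is smoothly unrecognizable.*

Here *unrecognizable* means that no algorithm decides whether a given closed PL 4-manifold is homeomorphic, respectively diffeomorphic, to the stated one.

**Corollary 3.** *There are Adian–Rabin families of types $(2,9)$, $(2,10)$ and $(4,11)$. The manifold $\#_n(S^2\times S^2)$ is topologically unrecognizable for $n\ge7$ and smoothly unrecognizable for $n\ge8$.*

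*Proof.* In the abelianization of $\Gamma$, relations (1) give $t^p=t^{g-1}=1$. Since $g\not\equiv1\pmod p$, we get $t=1$ there. Fact C gives type $(2,9)$. Repeating relators gives type $(2,r)$ for every $r\ge9$. Adding to type $(2,9)$ two generators, and two relators that kill them, gives type $(4,11)$. Now apply Fact D. ∎

The corresponding bounds in [KLR] are $7$ and $9$. That paper also reports that Gordon has obtained the smooth bound $8$ by modifying Borisov's group.

## 4. Three relators

We now prove Theorem 2 by making three savings in the presentation of $\Gamma$.

- We take $b$ to be a conjugate of $a$, so that (2) and (3) each become one relation.
- We take $a$ and $s$ to be powers of one generator, so that (2) disappears. This device, and the use of the index-two subgroup of the affine group, appear in [GKKL, §3.1].
- We merge (4) with the relation giving the order of $t$.

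Throughout, $F'$ denotes the commutator subgroup of the free group of rank two. We begin with a variant of the wreath product embedding of B. H. Neumann and H. Neumann [NN].

**Lemma 4.** *Let $G$ be generated by $x_1,\dots,x_k$. There are a group $E\ge G$, a power $N$ of $2$, elements $\alpha,\beta\in E$ with $\alpha^N=\beta^N=1$, and words $W_1,\dots,W_k\in F'$ such that $W_i(\alpha,\beta)=x_i$ for all $i$.*

*Proof.* Embed $G$ in $S=\operatorname{Sym}(G\times\{0,1\})$ by right multiplication on the first coordinate. Then $x_i$ is the square of the permutation
$$(y,0)\mapsto(y,1),\qquad (y,1)\mapsto(yx_i,0).$$
Every permutation is a product of two permutations of order at most $2$: on each cycle, finite or infinite, $j\mapsto j+1$ is $j\mapsto-j$ followed by $j\mapsto1-j$. So there are $\sigma_1,\dots,\sigma_{2k}\in S$ with $\sigma_j^2=1$ and
$$x_i=(\sigma_{2i-1}\sigma_{2i})^2=[\sigma_{2i-1},\sigma_{2i}].$$

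Let $N=2^{2k+1}$ and $E=S^{\mathbb Z/N}\rtimes\langle\beta\rangle$, where $\beta$ is the cyclic shift of order $N$. Identify $S$ with the factor at coordinate $0$. Let $\alpha$ have entry $\sigma_j$ at coordinate $2^j$, for $1\le j\le 2k$, and entry $1$ elsewhere. Then $\alpha^2=1$.

Let $\alpha_j$ be the conjugate of $\alpha$ by the power of $\beta$ that moves coordinate $2^j$ to $0$. Its support lies in $\{2^h-2^j:1\le h\le2k\}$. For $j\ne j'$, these sets meet only in $0$. Indeed, if $2^h+2^{j'}\equiv2^{h'}+2^j\pmod N$, then the two sides are equal, since both lie in $[1,N]$. Binary expansion then gives $h=j$.

Hence $[\alpha_{2i-1},\alpha_{2i}]=x_i$. Take $W_i$ to be this commutator, written as a word in $\alpha,\beta$. ∎

**Proposition 5.** *For every finitely presented group $G$, there is a 2-generator, 3-relator group $\Delta$ containing a central extension of $G$. One of the two generators is trivial in the abelianization of $\Delta$.*

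*Proof.* Let $G=\langle x_1,\dots,x_k\mid r_1,\dots,r_n\rangle$. Apply Lemma 4 and put $\rho_i=r_i(W_1,\dots,W_k)$. Then $\rho_i\in F'$ and $\rho_i(\alpha,\beta)=1$.

Choose a prime $p>\max(n,3)$ with $p\equiv3\pmod4$. Let $g$ be the square of a primitive root modulo $p^2$. Its order modulo $p^2$ is the odd number $q=p(p-1)/2$, so the group of units is $\{\pm1\}\times\langle g\rangle$. For each integer $i$ prime to $p$, we can therefore choose an integer
$$i^*\in\{\pm g^j: j\ge0\}\quad\text{with}\quad i^*\equiv i\pmod{p^2}.$$
Modulo $p$, the order of $g$ is $(p-1)/2$, which is odd and greater than $1$. So $g\not\equiv1\pmod p$, and no power of $g$ is $-1$ modulo $p$.

Choose $e$ with $e\equiv1\pmod N$ and $e\equiv0\pmod q$. Define words in two letters $c,t$ by
$$a=c^{e},\qquad s=c^{1-e},\qquad a_i=a^{t^i}\quad(i\in\mathbb Z),$$
and set
$$\Delta=\Big\langle\, c,t\ \Big|\ \ t^s=t^g,\quad [a,a^t]=1,\quad t^{p^2}=\prod_{i=1}^n\rho_i\big(a_{i^*},\,a_{(i+p)^*}\big)\Big\rangle .$$
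In the abelianization we have $t^{g-1}=t^{p^2}=1$, so $t=1$ there.

*Step 1: each $\rho_i(a_0,a_p)$ is central in $H=\langle a_0,a_p\rangle\le\Delta$.*

The elements $a$ and $s$ commute, being powers of $c$. Conjugating the second relation by $s^j$ gives $[a_0,a_{g^j}]=1$ for $j\ge0$. Conjugating this by $t^{-g^j}$ gives $[a_{-g^j},a_0]=1$. Thus $a$ commutes with the right side of the third relation, and hence with $t^{p^2}$.

It follows that $t^{p^2}$ commutes with every $a_i$, and that $a_i$ depends only on $i$ modulo $p^2$. Consequently $a_i$ and $a_j$ commute whenever $i\not\equiv j\pmod p$. So the subgroups $H^{t^i}=\langle a_i,a_{i+p}\rangle$, for $1\le i\le n$, commute with one another and with $t^{p^2}$. The third relation now reads
$$t^{p^2}=\prod_{i=1}^n\rho_i(a_0,a_p)^{t^i}.$$
Solving for the $i$th factor shows that it commutes with $H^{t^i}$, as required.

*Step 2: an action of $\Delta$.*

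Let
$$\Omega=\{(u,v)\in(\mathbb Z/p^2)^2:\ v-u=pg^j\text{ for some }j\ge0\}.$$
If $(u,v)\in\Omega$, then $u\ne v$ and $u\equiv v\pmod p$. For every $i$ we have $(i,i+p)\in\Omega$. On the other hand $(i+p,i)\notin\Omega$, since no power of $g$ is $-1$ modulo $p$.

View $E\times\Omega$ as a union of sheets indexed by $\Omega$, and define permutations by
$$(y;u,v)\,\hat t=(y;u+1,v+1),\qquad (y;u,v)\,\hat s=(y;gu,gv).$$
Let $\hat a$ act by right multiplication by $\alpha$ on the sheets with $u=0$, by $\beta$ on the sheets with $v=0$, and trivially on the others. Then $\hat a$ and $\hat s$ commute, and $\hat a^N=\hat s^{\,q}=1$. So the assignment
$$c\mapsto\hat a\hat s,\qquad t\mapsto\hat t$$
sends $a$ to $\hat a$ and $s$ to $\hat s$. The first relation of $\Delta$ clearly holds.

The image $\hat a_i$ of $a_i$ acts by $\alpha$ on the sheets with $u=i$, by $\beta$ on those with $v=i$, and trivially on the others. Since $u\equiv v\pmod p$ on every sheet, $\hat a_0$ and $\hat a_1$ have disjoint supports. This gives the second relation.

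A word $W\in F'$ is trivial whenever one of its two arguments is trivial. The only sheet on which both $\hat a_i$ and $\hat a_{i+p}$ can act nontrivially is $(i,i+p)$. Therefore
$$W(\hat a_i,\hat a_{i+p})\ \text{ acts by }W(\alpha,\beta)\text{ on sheet }(i,i+p),\text{ and trivially elsewhere.} \tag{5}$$
In particular $\rho_i(\hat a_i,\hat a_{i+p})=1$. Since also $\hat t^{\,p^2}=1$, the third relation holds.

*Step 3: the central extension.*

Let $\widetilde G\le H$ be generated by the elements $\tilde x_j=W_j(a_0,a_p)$. By (5), its action on sheet $(0,p)$ gives a surjection $\widetilde G\to G$ with $\tilde x_j\mapsto x_j$. The kernel is normally generated by the elements $r_i(\tilde x_1,\dots,\tilde x_k)=\rho_i(a_0,a_p)$. These are central by Step 1. ∎

Taking $G=K*\langle z\rangle$ and testing $[w,z]$, as in Section 2, already gives a 2-generator, 3-relator group with unsolvable word problem. To obtain an embedding, we split the central extension using the mitosis construction of Baumslag, Dyer and Heller [BDH].

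**Proof of Theorem 2.** Let $K$ be any finitely presented group, and let $L\ge K$ be the group constructed in the proof of Fact B. There $u$ and $v$ are conjugate and $x_i=(u^{v^i})^y(v^{u^i})^{-1}$, so $K\le[L,L]$.

Let $G$ be the HNN extension of $L\times L$ with stable letters $d,f$ and relations
$$(l,1)^d=(l,l),\qquad (l,1)^f=(1,l)\qquad(l\in L).$$
It is finitely presented, since it suffices to impose these relations on generators of $L$. By Proposition 5, it is enough to embed $K$ in an arbitrary central extension $\widetilde G$ of $G$.

Fix lifts of $d$ and $f$, denoted by the same letters. For $l\in L$, let $\tilde l$ be any lift of $(l,1)$, and put
$$\varphi(l)=\tilde l^{\,d}\,(\tilde l^{\,f})^{-1}.$$
This is a lift of $(l,1)$ that does not depend on the choice of $\tilde l$.

For fixed $l$, the map $h\mapsto[\tilde h,\tilde l^{\,f}]$ takes values in the central kernel. It is therefore a homomorphism from $L$ to an abelian group, and so it is trivial on $K$. Thus for $l,h\in K$ the element $\varphi(h)$ commutes with $\tilde l^{\,f}$, and
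$$\varphi(lh)=\tilde l^{\,d}\,\varphi(h)\,(\tilde l^{\,f})^{-1}=\varphi(l)\varphi(h).$$
So $\varphi|_K$ is a homomorphism. It is injective because it lifts $l\mapsto(l,1)$. ∎

**Corollary 6.** *There is an Adian–Rabin family of type $(2,4)$. The manifold $\#_n(S^2\times S^2)$ is topologically unrecognizable for $n\ge2$ and smoothly unrecognizable for $n\ge3$.*

*Proof.* In the proof of Theorem 2, take $K$ with unsolvable word problem. By Proposition 5, the resulting group $\Delta$ satisfies the hypothesis of Fact C with $m=3$. Apply Facts C and D, repeating relators to obtain the larger values of $n$. ∎
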